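\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathpazo}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Erg}{Erg}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbf Z}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcI}{\mathcal I}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcX}{\mathcal X}
\newcommand{\db}{\bar d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Kazhdan groups with a generic measure-preserving action}
\author{Claude}
\date{Autonomous unpublished manuscript}
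\subjclass[2020]{Primary 37A15, 54H11; Secondary 20F67, 22D55, 54E52}
\keywords{Measure-preserving actions, comeager conjugacy class, property (T), small cancellation, Baire category}

\begin{document}

\begin{abstract}
For a countable group $\Gamma$, let $\Hom(\Gamma,\Aut(\mu))$ be the Polish space of its probability measure-preserving actions. Melleray and Tsankov asked whether every conjugacy class in this space is meager when $\Gamma$ is infinite. We show that the answer is negative: there is an infinite, finitely generated, torsion-free group with a comeager conjugacy class of actions. The same group has a generic ergodic action, which is free and weakly mixing. Our examples have property (T), and every group with property (T) is a quotient of a group with a generic action. We also characterize the countable groups that have a generic action in terms of Ornstein's $\bar d$-metric.
\end{abstract}

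\maketitle

\section{Introduction}

A \emph{measure-preserving action} of a countable group $\Gamma$ is a homomorphism from $\Gamma$ to the automorphism group $\Aut(\mu)$ of an atomless standard probability space. These actions form a Polish space $\Hom(\Gamma,\Aut(\mu))$, on which $\Aut(\mu)$ acts by conjugation, and the ergodic ones form an invariant $G_\delta$ subset $\Erg(\Gamma)$; see \cite{Kec}. We say that $\Gamma$ has a \emph{generic action} if some conjugacy class is comeager in $\Hom(\Gamma,\Aut(\mu))$, and a \emph{generic ergodic action} if some class is comeager in $\Erg(\Gamma)$. There is always a dense conjugacy class \cite{GTW}, so either $\Gamma$ has a generic action or all classes are meager.

Finite groups have a generic action, namely the free one. For $\Gamma=\Z$, it is a classical fact that all conjugacy classes are meager. Foreman and Weiss~\cite{FW} proved this for every infinite amenable group, as a part of their theorem that no comeager set of actions can be classified by countable structures. Melleray and Tsankov \cite[Section~8, Question~(1)]{MT} asked whether conjugacy classes are meager for \emph{every} countably infinite group, both for measure-preserving actions and for isometric actions on the Urysohn space. For the Urysohn space, Doucha and Malicki~\cite{DM} showed that the answer is positive. We show that for measure-preserving actions it is negative.

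\begin{theorem}\label{thi:main}
There exists an infinite, finitely generated, torsion-free group that has a generic action and a generic ergodic action. The latter is free and weakly mixing.
\end{theorem}

For this group, then, the isomorphism problem of ergodic theory becomes trivial once a meager set is discarded. The group has Kazhdan's property (T). For such groups $\Erg(\Gamma)$ is closed and nowhere dense, so the two genericity assertions concern different actions.

Property (T) has been connected with generic representations before. An infinite Kazhdan group whose finite-dimensional representations are dense in the unitary dual would have a generic unitary representation \cite{KLP, DMV}, but we are not aware of any such group. The mechanism here is different: the group of Theorem~\ref{thi:main} has no non-trivial finite-dimensional representations at all. It is obtained by taking $Q$ trivial in the following more precise result.

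\begin{theorem}\label{thi:between}
Let $L$ be a torsion-free, hyperbolic, Kazhdan group and let $Q$ be a proper quotient of $L$. Then the quotient map factors through surjections $L\to\Gamma\to Q$, where $\Gamma$ is infinite, torsion-free, and has both a generic action and a generic ergodic action. Moreover, the kernel of $\Gamma\to Q$ is Kazhdan and is contained in every finite index subgroup of $\Gamma$.
\end{theorem}

\begin{cor}\label{ci:quotients}
Every Kazhdan group is a quotient of a Kazhdan group with a generic action. There are continuum many pairwise non-isomorphic finitely generated groups with a generic action.
\end{cor}

The proof starts from a reformulation of the problem. For a finite set $A$, let $\mcM(\Gamma,A)$ be the space of shift-invariant probability measures on $A^\Gamma$ with the weak$^*$ topology. Roughly speaking, we call a measure \emph{projectively isolated} if it can be pinned down in Ornstein's $\db$-metric by finitely many approximate local statistics, which are allowed to involve auxiliary symbols (Definition~\ref{df:isolated}).

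\begin{theorem}\label{thi:criterion}
A countable group $\Gamma$ has a generic action if and only if the projectively isolated measures are dense in $\mcM(\Gamma,A)$ for every finite set $A$.
\end{theorem}

This is a measurable counterpart of Doucha's characterization of the groups with a generic action on the Cantor space \cite{Dou}, from which we borrow the terminology. The main new step is Theorem~\ref{t:isolate}: \emph{every} ergodic measure of a Kazhdan group $Q$, even a Bernoulli measure, becomes projectively isolated when it is viewed as a measure for a suitable extension of $Q$. To prove it, we encode a uniquely ergodic model of the measure in the relations of the extension, and we recover the model from any nearby action by a spectral argument. That argument is modeled on the Fourier-analytic proof, by Alon, Dinur, Friedgut, and Sudakov~\cite{ADFS}, of the theorem of Greenwell and Lov\'asz~\cite{GL} that a proper $3$-coloring of a power of the triangle depends on only one coordinate.

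Passing to an extension creates new measures, which have to be dealt with in turn. We therefore construct $\Gamma$ between a sequence of hyperbolic groups that map onto it and a sequence of its quotients. At each step, a set of measures is either excluded by finitely many new relations or made to contain a projectively isolated measure. The group-theoretic tool is Osin's small cancellation theorem \cite{Osi10}, which we use as Belegradek and Osin~\cite{BO} did in their Rips construction with a Kazhdan kernel (see also \cite{OW}). The alternative between excluding a set and encoding one of its members was suggested by Miller and Soskova's construction of $\langle\text{self}\rangle$-PA sets in computability theory; see \cite{GKMS}.

\smallskip
\noindent\textbf{Notation.} $(X,\mu)$ is an atomless standard probability space. Acting groups are countable, and a \emph{Kazhdan group} is a countable discrete group with property (T). Such groups are finitely generated, and their class is closed under quotients and extensions \cite{BHV}. The letters $A,B,C$ denote non-empty finite sets. If $g$ is a transformation and $f$ is a function, then $gf=f\circ g^{-1}$. We identify $\Z/3$ with $\{0,1,-1\}$ and put $\omega=e^{2\pi i/3}$.

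\section{Preliminaries on invariant measures}

The group $\Gamma$ acts on $A^\Gamma$ by $(\gamma x)(\delta)=x(\gamma^{-1}\delta)$. The space $\mcM(\Gamma,A)$ is compact, convex, and metrizable, and its extreme points are the ergodic measures. Unless stated otherwise, topological terms refer to the weak$^*$ topology. We write $p_*\colon\mcM(\Gamma,A\times C)\to\mcM(\Gamma,A)$ for the projection.

Let $\rho$ be a measure-preserving action of $\Gamma$ on a standard probability space $(Y,\eta)$. An \emph{observable} is a measurable map $\alpha\colon Y\to A$. Its \emph{law}, denoted by $\law(\rho,\alpha)\in\mcM(\Gamma,A)$, is the image of $\eta$ under $y\mapsto(\alpha(\rho(\gamma)^{-1}y))_{\gamma\in\Gamma}$. For fixed $\alpha\colon X\to A$, the map $\pi\mapsto\law(\pi,\alpha)$ is continuous on $\Hom(\Gamma,\Aut(\mu))$.

For $\nu,\nu'\in\mcM(\Gamma,A)$, Ornstein's metric is defined by
\[
\db(\nu,\nu')=\min_\lambda\ \lambda\{(x,x') : x(1)\ne x'(1)\},
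\]
where $\lambda$ ranges over the joinings (invariant couplings) of $\nu$ and $\nu'$. It is jointly convex and lower semicontinuous, it does not increase under $p_*$, and its topology is finer than the weak$^*$ topology. We will also use the inequalities
\begin{equation}\label{eq:dbar}
\db\big(\law(\rho,\alpha),\law(\rho,\alpha')\big)\le\eta\{\alpha\ne\alpha'\}
\quad\text{and}\quad
\db(\nu,\nu')\le\|\nu-\nu'\|,
\end{equation}
where $\|\cdot\|$ is the total variation norm. For the second one, couple the invariant measure $\nu\wedge\nu'$ with itself diagonally and the two remainders independently.

If $G=\Gamma/K$, we identify $A^G$ with the set of $K$-fixed points of $A^\Gamma$. Then $\mcM(G,A)$ is a closed subset of $\mcM(\Gamma,A)$, the inclusion preserves $\db$ and ergodicity, and the law of a $K$-invariant observable belongs to $\mcM(G,A)$.

The first lemma is a standard way of passing from measures to actions.

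\begin{lemma}\label{l:transfer}
Let $U$ be a neighborhood of $\pi\in\Hom(\Gamma,\Aut(\mu))$, let $\alpha\colon X\to A$ be an observable, and let $\eps>0$. There exist an observable $\beta\colon X\to A\times C$ with first component $\alpha$ and an open set $O\ni\law(\pi,\beta)$ with the following property. If $\rho$ is an action on an atomless standard space $(Y,\eta)$ and $\law(\rho,\beta')\in O$, then there is an isomorphism $\theta\colon(Y,\eta)\to(X,\mu)$ such that
\[
\theta\rho\theta^{-1}\in U\quad\text{and}\quad\eta\{\beta\circ\theta\ne\beta'\}<\eps.
\]
\end{lemma}

\begin{proof}
Choose $\beta$, a finite set $F\subseteq\Gamma$ containing $1$, and $0<\delta<\eps$ so that $U$ contains every $\pi'$ with $\mu\{\beta\circ\pi'(\gamma)^{-1}\ne\beta\circ\pi(\gamma)^{-1}\}<2\delta$ for all $\gamma\in F$. Let $O$ consist of the measures whose marginal on $(A\times C)^F$ is at distance less than $\delta$ in norm from that of $\law(\pi,\beta)$. Suppose that $\law(\rho,\beta')\in O$. As both spaces are atomless, there is an isomorphism $\theta$ such that, outside a set of measure less than $\delta$,
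\[
\beta(\pi(\gamma)^{-1}\theta y)=\beta'(\rho(\gamma)^{-1}y)\quad\text{for all }\gamma\in F.
\]
Taking $\gamma=1$ gives $\eta\{\beta\circ\theta\ne\beta'\}<\delta$. Hence, for each $\gamma\in F$, we have $\beta(\pi(\gamma)^{-1}\theta y)=\beta(\theta\rho(\gamma)^{-1}y)$ outside a set of measure less than $2\delta$.
\end{proof}

Recall that if $K$ is Kazhdan, there are a finite set $F\subseteq K$ and a constant $c$ such that every vector $f$ in every unitary representation satisfies
\begin{equation}\label{eq:T}
\|f-P_Kf\|\le c\max_{k\in F}\|kf-f\|,
\end{equation}
where $P_K$ is the projection onto the $K$-invariant vectors.

\begin{lemma}\label{l:round}
Let a Kazhdan group $K$ act on probability spaces $(Y_n,\eta_n)$, preserving the measures, and let $\alpha_n\colon Y_n\to A$ be observables with $\eta_n\{\alpha_n\circ k\ne\alpha_n\}\to0$ for all $k\in K$. Then there are $K$-invariant observables $\alpha_n'$ with $\eta_n\{\alpha_n'\ne\alpha_n\}\to0$.
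\end{lemma}

\begin{proof}
Order $A$ and let $\alpha'_n(y)$ be the first $a$ that maximizes $(P_K\one_{\{\alpha_n=a\}})(y)$. If $\alpha_n(y)=a\ne\alpha_n'(y)$, then $(P_K\one_{\{\alpha_n=a\}})(y)\le1/2$. Now apply \eqref{eq:T}.
\end{proof}

The next lemma is a consequence of the uniqueness of invariant means for ergodic actions of Kazhdan groups \cite{Ros, Sch}, whose proof we recall.

\begin{lemma}\label{l:model}
Let $Q$ be a Kazhdan group and let $\nu\in\mcM(Q,A)$ be ergodic. There exist a continuous action of $Q$ on a compact, metrizable, zero-dimensional space $Z$ with a unique invariant probability measure $m$, and a continuous observable $\alpha\colon Z\to A$ whose law under $m$ is $\nu$.
\end{lemma}

\begin{proof}
Let $\mcB$ be the measure algebra of $(A^Q,\nu)$. By a \emph{mean} on a subalgebra of $\mcB$ we understand a finitely additive probability measure. By Day's convexity argument, any invariant mean on $\mcB$ is a weak$^*$ limit of a net of probability densities $h_i\in L^1(\nu)$ with $\|qh_i-h_i\|_1\to0$ for all $q\in Q$. The unit vectors $\sqrt{h_i}$ are then almost invariant, so they converge to $1$ in $L^2(\nu)$ by \eqref{eq:T} and ergodicity. Thus $h_i\to1$ in $L^1(\nu)$, and $\nu$ is the only invariant mean on $\mcB$.

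For each $D\in\mcB$ and $k\ge1$, there is a countable invariant subalgebra containing $D$ on which every invariant mean $\nu'$ satisfies $|\nu'(D)-\nu(D)|<1/k$. Otherwise, extend the counterexamples by zero and take a cluster point in $[0,1]^{\mcB}$ along the directed set of such subalgebras; this would be a second invariant mean on $\mcB$. Starting from the cylinder sets and applying this observation countably many times, we obtain a countable invariant subalgebra that contains the cylinder sets and on which $\nu$ is the only invariant mean. Let $Z$ be its Stone space, and let $\alpha$ correspond to the partition of $A^Q$ according to the coordinate at $1$.
\end{proof}

\section{A criterion for the existence of a generic action}

\begin{defn}\label{df:isolated}
Let $\nu\in\mcM(\Gamma,A)$ and $\eps>0$. An \emph{$\eps$-witness} for $\nu$ is a measure $\tilde\nu\in\mcM(\Gamma,A\times C)$, for some finite $C$, such that $p_*\tilde\nu=\nu$ and
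\[
\db(p_*\kappa,\nu)<\eps\quad\text{for all $\kappa$ in some neighborhood of }\tilde\nu.
\]
We say that $\nu$ is \emph{projectively isolated} if it has an $\eps$-witness for every $\eps>0$. The set of these measures is denoted by $\mcI(\Gamma,A)$. The set of measures that have an \emph{ergodic} $\eps$-witness for every $\eps>0$ is denoted by $\mcI_e(\Gamma,A)$.
\end{defn}

We will use a criterion of Rosendal \cite[Proposition~3.2]{BMT}. A continuous, topologically transitive action of a Polish group on a Polish space has a comeager orbit if and only if the following holds: for every neighborhood $W$ of the identity and every non-empty open set $U$, there is a non-empty open $V\subseteq U$ such that $(W\cdot V_1)\cap V_2\ne\emptyset$ for all non-empty open $V_1,V_2\subseteq V$.

The first part of the next result is Theorem~\ref{thi:criterion}.

\begin{theorem}\label{t:criterion}
Let $\Gamma$ be a countable group.
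\begin{enumerate}
\item $\Gamma$ has a generic action if and only if $\mcI(\Gamma,A)$ is dense in $\mcM(\Gamma,A)$ for every $A$.
\item If $\Gamma$ is infinite and, for every $A$, the closure of $\mcI_e(\Gamma,A)$ contains all ergodic measures, then $\Gamma$ has a generic ergodic action.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the sufficiency in (i) together with (ii). Let $\mcX$ be $\Hom(\Gamma,\Aut(\mu))$ in the first case and $\Erg(\Gamma)$ in the second. The sets
\[
W(\alpha,\delta)=\{T\in\Aut(\mu):\mu\{\alpha\circ T\ne\alpha\}<\delta\}
\]
form a basis at the identity of $\Aut(\mu)$. We claim that if $V_1,V_2$ are open in $\mcX$ and $\pi_i\in V_i$, then
\begin{equation}\label{eq:amalg}
\db\big(\law(\pi_1,\alpha),\law(\pi_2,\alpha)\big)<\delta\implies(W(\alpha,\delta)\cdot V_1)\cap V_2\ne\emptyset.
\end{equation}
Indeed, the relatively independent extension of an optimal joining of the two laws is a joining $\lambda$ of $\pi_1$ and $\pi_2$ with $\lambda\{\alpha(x_1)\ne\alpha(x_2)\}<\delta$. If the $\pi_i$ are ergodic, almost all ergodic components of $\lambda$ are again joinings of $\pi_1$ and $\pi_2$, so we may take $\lambda$ ergodic. Let $\rho$ be the action $\pi_1\times\pi_2$ on $(X^2,\lambda)$. As $\pi_i$ is a factor of $\rho$, Lemma~\ref{l:transfer} gives isomorphisms $\theta_i\colon(X^2,\lambda)\to(X,\mu)$ such that $\theta_i\rho\theta_i^{-1}\in V_i$ and $\lambda\{\alpha(\theta_i(x_1,x_2))\ne\alpha(x_i)\}$ is as small as we wish. We can thus arrange that $\theta_2\theta_1^{-1}\in W(\alpha,\delta)$, which proves the claim. Taking $\alpha$ constant, we see in particular that the action on $\mcX$ is topologically transitive.

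Now fix $W=W(\alpha,4\eps)$ and an open set $U\subseteq\Hom(\Gamma,\Aut(\mu))$ containing some $\pi\in\mcX$. Let $\beta\colon X\to B$ and $O$ be given by Lemma~\ref{l:transfer}. By hypothesis, some $\nu\in O$ has an $\eps$-witness $\tilde\nu\in\mcM(\Gamma,B\times C)$, ergodic in case (ii). Let $O'$ be an open neighborhood of $\tilde\nu$ as in Definition~\ref{df:isolated}. The product of the shift on $((B\times C)^\Gamma,\tilde\nu)$ with the Bernoulli shift $[0,1]^\Gamma$ is an action on an atomless space, and it is ergodic in case (ii). Applying Lemma~\ref{l:transfer} to it, we find $\pi'\in U\cap\mcX$ and an observable $(\beta',\xi)\colon X\to B\times C$ with $\law(\pi',(\beta',\xi))=\tilde\nu$ and $\mu\{\beta'\ne\beta\}<\eps$. The set
\[
V=\{\rho\in U\cap\mcX:\law(\rho,(\beta',\xi))\in O'\}
\]
is therefore non-empty and open in $\mcX$. Every $\rho\in V$ satisfies $\db(\law(\rho,\beta),\nu)<2\eps$. Since $\alpha$ is a component of $\beta$, the laws of $\alpha$ under any two elements of $V$ are at $\db$-distance less than $4\eps$. By \eqref{eq:amalg}, Rosendal's criterion is satisfied.

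For the converse in (i), let $\pi$ have a comeager class. Every element of $\mcM(\Gamma,A)$ is the law of an observable for some action on $X$, and $\law(T\pi T^{-1},\alpha)=\law(\pi,\alpha\circ T)$. Hence the measures $\nu=\law(\pi,\alpha)$ are dense, and it suffices to show that they are projectively isolated. By Effros's theorem \cite[Theorem~3.2.4]{Gao}, $W(\alpha,\eps)\cdot\pi$ is open in the class of $\pi$, so its closure contains a neighborhood $U$ of $\pi$. By lower semicontinuity, $\db(\law(\rho,\alpha),\nu)\le\eps$ for all $\rho\in U$. Let $\beta$ and $O$ be given by Lemma~\ref{l:transfer}. Each $\kappa\in O$ has the form $\law(\rho,\beta')$ with $\rho\in U$ and $\mu\{\beta'\ne\beta\}<\eps$, so $\db(p_*\kappa,\nu)<2\eps$. Thus $\law(\pi,\beta)$ is a $2\eps$-witness for $\nu$.
\end{proof}

Property (T) gives two permanence properties.

\begin{lemma}\label{l:permanence}
\leavevmode
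\begin{enumerate}
\item If $K$ is a normal Kazhdan subgroup of $\Gamma$, then $\mcI_e(\Gamma/K,A)\subseteq\mcI_e(\Gamma,A)$.
\item If $\Gamma$ is Kazhdan, then $\mcI(\Gamma,A)$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tilde\nu\in\mcM(\Gamma/K,A\times C)$ be an ergodic $\eps$-witness for $\nu$, and let $\kappa_n\to\tilde\nu$ in $\mcM(\Gamma,A\times C)$. Lemma~\ref{l:round}, applied to the coordinate at $1$, gives $\kappa_n'\in\mcM(\Gamma/K,A\times C)$ with $\db(\kappa_n,\kappa_n')\to0$. Then $\kappa'_n\to\tilde\nu$, so $\limsup_n\db(p_*\kappa_n,\nu)\le\eps$. Hence $\tilde\nu$ is a $2\eps$-witness with respect to $\Gamma$.

(ii) Let $\nu=t_0\nu_0+t_1\nu_1$ with $t_i>0$ and $t_0+t_1=1$, and let $\tilde\nu_i\in\mcM(\Gamma,A\times C_i)$ be an $\eps$-witness for $\nu_i$. Put $C=C_0\sqcup C_1$ and $\tilde\nu=t_0\tilde\nu_0+t_1\tilde\nu_1\in\mcM(\Gamma,A\times C)$, and let $\kappa_n\to\tilde\nu$. Write $(\beta,\xi)$ for the coordinate at $1$. By Lemma~\ref{l:round}, there are $\Gamma$-invariant partitions $\{Y_{n,0},Y_{n,1}\}$ with $\kappa_n(Y_{n,i}\mathbin{\triangle}\{\xi\in C_i\})\to0$. Modify $\xi$ on a set of $\kappa_n$-measure $o(1)$ so that it takes values in $C_i$ on $Y_{n,i}$, and let $\kappa_{n,i}\in\mcM(\Gamma,A\times C_i)$ be the law of the modified pair conditioned on $Y_{n,i}$. Then $\kappa_{n,i}\to\tilde\nu_i$, $\kappa_n(Y_{n,i})\to t_i$, and
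\[
p_*\kappa_n=\kappa_n(Y_{n,0})\,p_*\kappa_{n,0}+\kappa_n(Y_{n,1})\,p_*\kappa_{n,1}.
\]
By the convexity of $\db$ and \eqref{eq:dbar}, $\limsup_n\db(p_*\kappa_n,\nu)\le\eps$. So $\tilde\nu$ is a $2\eps$-witness for $\nu$.
\end{proof}

\begin{cor}\label{c:hull}
Let $\Gamma$ be an infinite Kazhdan group such that the convex hull of $\mcI_e(\Gamma,A)$ is dense in $\mcM(\Gamma,A)$ for every $A$. Then $\Gamma$ has a generic action and a generic ergodic action.
\end{cor}

\begin{proof}
By Lemma~\ref{l:permanence}~(ii), $\mcI(\Gamma,A)$ is dense. By Milman's converse to the Krein--Milman theorem, the closure of $\mcI_e(\Gamma,A)$ contains all ergodic measures. Now apply Theorem~\ref{t:criterion}.
\end{proof}

\section{Isolating an ergodic measure}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{t:isolate}
Let $Q$ be a Kazhdan group and let $\nu\in\mcM(Q,A)$ be ergodic. There exist a finitely generated group $E$ and a surjective homomorphism $\psi\colon E\to Q$ with the following property. If $G$ is a countable group containing $E$ and $\psi$ extends to a homomorphism $\phi\colon G\to Q$ with Kazhdan kernel, then $\nu\in\mcI_e(G,A)$.
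\end{theorem}

\subsection{The group $E$}
Let $Z$, $m$, and $\alpha$ be as in Lemma~\ref{l:model}. Consider the countable abelian groups of continuous functions
\[
M=C(Z,\Z/3)\quad\text{and}\quad R=C(Z,\{\pm1\}),
\]
the first under addition and the second under multiplication. The group $Q$ acts on both, and $R$ acts on $M$ by multiplication. Put
\[
\Sigma=R\rtimes Q\quad\text{and}\quad\Delta=M\rtimes\Sigma,
\]
and write $\tau_s$ for the element of $\Delta$ corresponding to $s\in M$. We abbreviate $\tau=\tau_{\one}$, where $\one$ is the constant function, and $\tau_a=\tau_{\one_{\{\alpha=a\}}}$ for $a\in A$. The group $\Delta$ acts on $Z\times\Z/3$ by
\begin{equation}\label{eq:Delta}
\tau_s(z,i)=(z,i+s(z)),\qquad r(z,i)=(z,r(z)i),\qquad q(z,i)=(qz,i).
\end{equation}

Let $H=\mathrm{SL}_3(\mathbf F_2[t])$, where $\mathbf F_2$ is the field with two elements. This is a Kazhdan group, being a lattice in $\mathrm{SL}_3$ of a local field \cite{BHV}. It contains the additive group of $\mathbf F_2[t]$, hence a copy of $R$. Define
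\[
E=\Delta*_RH,
\]
and let $\psi\colon E\to Q$ be the identity on $Q$ and trivial on $M$ and $H$. The $R$-orbit of $\one$ generates $M$, because $\one+r\one=-\one_{\{r=1\}}$. So $E$ is generated by $Q$, $H$, and $\tau$, and it is finitely generated.

Now fix $G$ and $\phi$ as in the theorem, and put $K=\ker\phi$. We let $G$ act on $Z$ and on $A^Q$ through $\phi$. Note that $Q$ is also a subgroup of $G$, and that $M,R,H\le K$.

\subsection{The witness}
Write $(\beta,\xi)$ for the coordinate at $1$ on the space $(A\times\Z/3)^G$, and define a function $f$ on this space by
\[
f=\sqrt2\ \text{ on }\{\xi=0\},\qquad f=-1/\sqrt2\ \text{ on }\{\xi\ne0\}.
\]
Call $\kappa\in\mcM(G,A\times\Z/3)$ \emph{admissible} if the following hold $\kappa$-almost everywhere:
\begin{align}
&\beta\circ k=\beta\quad\text{for all }k\in K,\label{eq:a1}\\
&gf=f\quad\text{for all }g\in Q\cup H,\label{eq:a2}\\
&f+\tau f+\tau^2f=0\quad\text{and}\quad f^2+(\tau f)^2+(\tau^2f)^2=3,\label{eq:a3}\\
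&\one_{\{\beta\ne a\}}\cdot(\tau_af-f)=0\quad\text{for all }a\in A.\label{eq:a4}
\end{align}

\begin{lemma}\label{l:exists}
There is an ergodic admissible measure.
\end{lemma}

\begin{proof}
Let $Y$ be the set of pairs $(z,w)\in Z\times(\Z/3)^G$ such that, for all $g\in G$,
\begin{align}
\big((gd)^{-1}z,\,w(gd)\big)&=d^{-1}\big(g^{-1}z,\,w(g)\big)&&\text{for all }d\in\Delta,\label{eq:Y1}\\
w(gh)=0&\iff w(g)=0&&\text{for all }h\in H.\label{eq:Y2}
\end{align}
This is a closed set, invariant under the diagonal action of $G$. We construct an invariant probability measure on it.

Consider the graph with vertex set $G/\Delta\sqcup G/H$ and edge set $G/R$, in which $gR$ joins $g\Delta$ to $gH$. Its connected components are copies of the Bass--Serre tree of $E$, so it is a countable forest. Fix $z\in Z$. For each coset $v\in G/\Delta$, the set $W_v(z)$ of functions $w\colon v\to\Z/3$ satisfying \eqref{eq:Y1} has three elements, and evaluation at any $g\in v$ is a bijection $W_v(z)\to\Z/3$. Attach to the vertex $v$ the set $W_v(z)$ with the uniform measure. Attach to each vertex in $G/H$ the set $\{\text{zero},\text{non-zero}\}$ with masses $1/3$ and $2/3$. For an edge $gR$, consider the map on $W_{g\Delta}(z)$ that records whether $w(g)$ is zero. It depends only on the coset $gR$, since $R$ acts on $\Z/3$ by signs. It is measure-preserving, so its graph is a coupling of the measures at the two ends of the edge.

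These data define a Markov random field on the forest. In each component, independently, choose a root and sample its value; then sample the value at every other vertex given the value at its parent, using the coupling on the edge between them. The resulting distribution does not depend on the roots. Indeed, on a finite subtree, the probability of a configuration is the product of the edge probabilities divided by the product of the vertex probabilities, each of the latter raised to the power $\deg-1$.

The values at the vertices in $G/\Delta$ form a random function $w\colon G\to\Z/3$ with $(z,w)\in Y$ almost surely. Let $\eta_z$ be its distribution. The $\eta_z$-measure of a cylinder set is a locally constant function of $z$. An element $g\in G$ carries the data for $z$ to the data for $gz$, so $g_*\eta_z=\eta_{gz}$. Therefore $\eta=\int\delta_z\times\eta_z\,dm(z)$ is a $G$-invariant probability measure on $Y$.

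Let $\kappa$ be the law of the observable $(z,w)\mapsto(\alpha(z),w(1))$. Condition \eqref{eq:a1} holds because $K$ acts trivially on $Z$, and $f$ is $H$-invariant by \eqref{eq:Y2}. By \eqref{eq:Y1}, the map $(z,w)\mapsto(z,w(1))$ is $\Delta$-equivariant, so the remaining identities follow from \eqref{eq:Delta}. Thus $\kappa$ is admissible, and so are almost all of its ergodic components.
\end{proof}

\subsection{Measures close to the witness}
We now recover $Z$ from the spectral decomposition of $f$ with respect to $M$.

\begin{lemma}\label{l:rigid}
If $\kappa$ is admissible and $\kappa_n\to\kappa$ in $\mcM(G,A\times\Z/3)$, then $\db(p_*\kappa_n,\nu)\to0$.
\end{lemma}

\begin{proof}
Norms of functions and projections are taken with respect to $\kappa_n$. Each of the identities in \eqref{eq:a1}--\eqref{eq:a4} says that a certain clopen set is $\kappa$-null, so it holds outside a set of $\kappa_n$-measure $o(1)$.

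\smallskip
\textbf{Step 1. Exact invariance.}
By Lemma~\ref{l:round}, there are $K$-invariant observables $\beta_n$ with $\kappa_n\{\beta_n\ne\beta\}\to0$. By \eqref{eq:T}, $\|f-P_Qf\|_2\to0$ and
\[
\|f-P_Rf\|_2\le\|f-P_Hf\|_2\to0.
\]
As $Q$ normalizes $R$, the function $f_n=P_QP_Rf$ is $\Sigma$-invariant. It is real, bounded by $\sqrt2$, and satisfies $\|f_n-f\|_2\to0$. Consequently,
\begin{gather}
\delta_n:=\big\|\tfrac13(f_n+\tau f_n+\tau^2f_n)\big\|_2^2\to0,\label{eq:b1}\\
\big\|\tfrac13\big(f_n^2+(\tau f_n)^2+(\tau^2f_n)^2\big)-1\big\|_1\to0,\label{eq:b2}\\
\big\|\one_{\{\beta_n\ne a\}}\cdot(\tau_af_n-f_n)\big\|_2\to0\quad\text{for all }a\in A.\label{eq:b3}
\end{gather}
Define a map $b_n$ with values in $A^Q$ by $b_n(y)(q)=\beta_n(q^{-1}y)$. Since $K$ is normal and $G=KQ$, this map is $K$-invariant and $G$-equivariant. The measure $\nu_n=(b_n)_*\kappa_n\in\mcM(Q,A)$ is the law of $\beta_n$, so by \eqref{eq:dbar} it suffices to prove that $\db(\nu_n,\nu)\to0$.

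\smallskip
\textbf{Step 2. The spectral measure.}
Let $\hat M=\Hom(M,\Z/3)$ be the dual of $M$. For $u\in C(A^Q)$, multiplication by $u\circ b_n$ commutes with all $\tau_s$, because $M\le K$. Hence there is a $*$-representation $\Phi_n$ of $C(A^Q\times\hat M)$ on $L^2(\kappa_n)$ that sends the function $u(x)\omega^{\chi(s)}$ to the operator $(u\circ b_n)\tau_s$. Let $\sigma_n$ be the finite positive measure on $A^Q\times\hat M$ given by
\[
\int v\,d\sigma_n=\langle\Phi_n(v)f_n,f_n\rangle.
\]
The group $\Sigma$ acts on $A^Q\times\hat M$ by $g(x,\chi)=(gx,\chi\circ g^{-1})$, and we have $g\Phi_n(v)g^{-1}=\Phi_n(gv)$ for $g\in\Sigma$. As $f_n$ is $\Sigma$-invariant, so is $\sigma_n$.

The first marginal of $\sigma_n$ is $(b_n)_*(f_n^2\kappa_n)$. It does not change if we replace $f_n$ by $\tau f_n$ or $\tau^2f_n$, since $b_n\circ\tau=b_n$. By \eqref{eq:b2}, it is therefore within $o(1)$ of $\nu_n$ in total variation. In particular, the total mass of $\sigma_n$ tends to $1$.

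\smallskip
\textbf{Step 3. Concentration on evaluations.}
For $z\in Z$, let $\ev_z\in\hat M$ be the evaluation at $z$. The set $D=\{\pm\ev_z:z\in Z\}$ is $Q$-equivariantly homeomorphic to $Z\times\{\pm1\}$. We claim that
\begin{equation}\label{eq:dictator}
\sigma_n\{\chi\notin D\}\le4\delta_n.
\end{equation}

The operator $\frac13(1+\tau+\tau^2)$ is the image under $\Phi_n$ of the indicator function of $\{\chi(\one)=0\}$, so $\sigma_n\{\chi(\one)=0\}=\delta_n$. By $R$-invariance,
\begin{equation}\label{eq:signs}
\sigma_n\{\chi(r\one)=0\}=\delta_n\quad\text{for all }r\in R.
\end{equation}
Let $(\mcP_k)$ be a refining sequence of finite clopen partitions of $Z$ with mesh tending to $0$. Let $D_k$ be the set of $\chi$ for which there is exactly one $P\in\mcP_k$ with $\chi(\one_P)\ne0$. The sets $D_k$ decrease, and their intersection is $D$: if $\chi$ lies in all of them, its distinguished cells shrink to a point $z$, and $\chi=\pm\ev_z$.

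Fix $k$ and choose $r$ uniformly among the elements of $R$ that are constant on the cells of $\mcP_k$. If there are exactly $j$ cells $P\in\mcP_k$ with $\chi(\one_P)\ne0$, then $\chi(r\one)$ is a sum of $j$ independent random signs in $\Z/3$. It vanishes with probability
\[
\tfrac13\big(1+2(-\tfrac12)^j\big),
\]
which is at least $1/4$ unless $j=1$. Averaging \eqref{eq:signs} over $r$ gives $\sigma_n\{\chi\notin D_k\}\le4\delta_n$. Letting $k\to\infty$ proves \eqref{eq:dictator}.

\smallskip
\textbf{Step 4. The joining.}
Restrict $\sigma_n$ to $A^Q\times D$ and push it forward by $(x,\pm\ev_z)\mapsto(x,z)$. The result has total mass $1-o(1)$. For large $n$, normalize it to obtain a $Q$-invariant probability measure $\lambda_n$ on $A^Q\times Z$. By unique ergodicity, the second marginal of $\lambda_n$ is exactly $m$. By Step~2 and \eqref{eq:dictator}, its first marginal $\nu_n'$ satisfies $\|\nu_n'-\nu_n\|\to0$. For $a\in A$, we have
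\begin{align*}
\big\|\one_{\{\beta_n\ne a\}}\cdot(\tau_af_n-f_n)\big\|_2^2
&=\int\one_{\{x(1)\ne a\}}\,\big|\omega^{\chi(\one_{\{\alpha=a\}})}-1\big|^2\,d\sigma_n(x,\chi)\\
&\ge3\,\sigma_n\{(x,\pm\ev_z):x(1)\ne a,\ \alpha(z)=a\}.
\end{align*}
Summing over $a$ and using \eqref{eq:b3}, we get $\lambda_n\{x(1)\ne\alpha(z)\}\to0$. As the law of $\alpha$ under $m$ is $\nu$, this shows that $\db(\nu_n',\nu)\to0$. By \eqref{eq:dbar}, $\db(\nu_n,\nu)\to0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:isolate}]
Let $\kappa$ be given by Lemma~\ref{l:exists}. Lemma~\ref{l:rigid}, applied to the constant sequence, shows that $p_*\kappa=\nu$. Applied to arbitrary sequences, it shows that $\kappa$ is an $\eps$-witness for every $\eps>0$.
\end{proof}

\section{The construction of the group}

\subsection{Small cancellation}
Let $P$ be a finitely generated group that is hyperbolic relative to a subgroup $E$. An element $g\in P$ is \emph{loxodromic} if it has infinite order and is not conjugate into $E$. It then lies in a unique maximal virtually cyclic subgroup, namely
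\[
\mathcal E(g)=\{h\in P:h^{-1}g^nh=g^{\pm n}\text{ for some }n\ge1\}.
\]
A subgroup $S\le P$ is \emph{suitable} if it contains loxodromic elements and the intersection of the groups $\mathcal E(g)$, over all loxodromic $g\in S$, is trivial. Suitable subgroups are not cyclic, and suitability passes to larger subgroups and to finite index subgroups. We use Osin's theorem \cite[Theorem~2.4]{Osi10} in the form stated in \cite[Theorem~2.1]{BO}.

\begin{theorem}[Osin]\label{t:Osin}
Let $P$ and $E$ be as above, let $S\le P$ be suitable, and let $t_1,\dots,t_k\in P$. There exist $w_1,\dots,w_k\in S$ such that the quotient $\bar P$ of $P$ by the normal closure of $\{t_1w_1,\dots,t_kw_k\}$ has the following properties: the quotient map is injective on $E$; $\bar P$ is hyperbolic relative to the image of $E$; the image of $S$ is suitable in $\bar P$; and $\bar P$ is torsion-free if $P$ is.
\end{theorem}

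We also need some standard facts. If $L$ is hyperbolic, then $L*E$ is hyperbolic relative to $E$, and a group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Theorem~2.40 and Corollary~2.41]{Osi06}. Suppose now that $L$ is torsion-free and hyperbolic. For $g\in L\setminus\{1\}$, the group $\mathcal E(g)$, computed in $L$ or in $L*E$, is the maximal cyclic subgroup of $L$ containing $g$, and distinct maximal cyclic subgroups intersect trivially. It follows that every non-cyclic $S\le L$ is suitable in $L*E$, and that the non-trivial normal subgroups of such an $S$ are non-cyclic. Finally, such an $S$ contains a free group of rank $2$, so it has a proper non-cyclic subgroup.

\subsection{Conditions}
Fix a non-trivial, torsion-free, hyperbolic, Kazhdan group $L_0$. We regard its quotients as equipped with the map from $L_0$, so that an arrow between two of them is the canonical surjection. All of them are Kazhdan, and their spaces of invariant measures are closed subsets of $\mcM(L_0,A)$. If $G$ is a quotient of $L$, we write $S^G$ and $t^G$ for the images in $G$ of a subgroup $S\le L$ and an element $t\in L$.

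\begin{defn}
A \emph{condition} is a triple $(L,Q,S)$, where $L_0\to L\to Q$, the group $L$ is torsion-free and hyperbolic, and $S$ is a non-cyclic subgroup of $\ker(L\to Q)$. A condition $(L',Q',S')$ \emph{extends} $(L,Q,S)$ if
\begin{enumerate}
\item $L\to L'\to Q'\to Q$ and $S'\le S^{L'}$;
\item $\ker(Q'\to Q)=S^{Q'}$, and this kernel is contained in every finite index subgroup of $Q'$.
\end{enumerate}
\end{defn}

A condition should be thought of as the promise that $L\to\Gamma\to Q$ and $\ker(\Gamma\to Q)=S^\Gamma$. Note that (ii) is automatic when $Q'=Q$. Extension is transitive. Indeed, if $(L'',Q'',S'')$ extends $(L',Q',S')$, which extends $(L,Q,S)$, then
\[
\ker(Q''\to Q)=S^{Q''}\ker(Q''\to Q')=S^{Q''}(S')^{Q''}=S^{Q''}.
\]
Moreover, a finite index subgroup of $Q''$ contains $\ker(Q''\to Q')$, and its image in $Q'$ contains $\ker(Q'\to Q)$.

\begin{lemma}\label{l:upper}
Let $(L,Q,S)$ be a condition and let $t\in\ker(L\to Q)$. There is an extension $(L',Q,S')$ such that $S'$ is Kazhdan and $t^{L'}\in S^{L'}$.
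\end{lemma}

\begin{proof}
Let $\Lambda$ be a copy of $L_0$, and extend $L\to Q$ to $L*\Lambda$ by sending $\Lambda$ to $1$. Apply Theorem~\ref{t:Osin} to the group $L*\Lambda$ relative to $\Lambda$, the subgroup $S$, and a finite list consisting of $t$ and generators of $\Lambda$. Let $L'$ be the resulting quotient. The new relators have trivial image in $Q$, so $L'$ maps onto $Q$. The group $\Lambda$ embeds in $L'$, and its image $S'$ lies in the image of $S$, as does the image of $t$. In particular, $L\to L'$ is surjective. Finally, $L'$ is torsion-free and hyperbolic relative to the hyperbolic group $S'$, so it is hyperbolic.
\end{proof}

\begin{lemma}\label{l:lower}
Let $(L,Q,S)$ be a condition, $E$ a finitely generated group, and $\psi\colon E\to Q$ a homomorphism. There is an extension $(L,G,S')$ such that $G$ contains $E$ and the map $G\to Q$ extends $\psi$.

If $E$ is trivial, $G$ can be taken to be the direct limit of a sequence $L\to P_1\to P_2\to\cdots$ such that every $(P_j,Q,S^{P_j})$ is a condition.
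\end{lemma}

\begin{proof}
Let $P_0=L*E$, and let $\Psi\colon P_0\to Q$ be the homomorphism defined by $L\to Q$ and $\psi$. List the elements of $\ker\Psi$ as $t_1,t_2,\dots$, each of them occurring infinitely often. Choose a proper non-cyclic subgroup $S_*<S$. Let $N_j$ be the intersection of all subgroups of $L$ of index at most $j$; it has finite index, as $L$ is finitely generated.

Construct $P_j$ from $P_{j-1}$ by applying Theorem~\ref{t:Osin} to the image of $t_j$ and the image of $S_*\cap N_j$. This is possible by induction: if the image of $S_*$ is suitable in $P_{j-1}$, then so is the image of $S_*\cap N_j$; the latter stays suitable in $P_j$, and hence so does the image of $S_*$.

Let $G$ be the direct limit of the $P_j$. Then $E$ embeds in $G$. All added relators come from $\ker\Psi$, so $\Psi$ induces a homomorphism $G\to Q$ extending $\psi$. Its kernel is the image of $\ker\Psi$. By construction, this is contained in the image of $S_*\cap N_j$ for every $j$. As $L$ maps onto $Q$, it follows that $L$ maps onto $G$, that
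\[
\ker(G\to Q)=S_*^G=S^G,
\]
and that this kernel lies in every finite index subgroup of $G$. Since $S_*\ne S$, the normal subgroup $S'=S\cap\ker(L\to G)$ of $S$ is non-trivial, and therefore non-cyclic. Thus $(L,G,S')$ is a condition extending $(L,Q,S)$.

If $E$ is trivial, every $P_j$ is a torsion-free hyperbolic quotient of $L$ in which the image of $S$ is suitable. This gives the last assertion.
\end{proof}

The next lemma is where Theorem~\ref{t:isolate} enters.

\begin{lemma}\label{l:decide}
Let $u$ be a continuous real function on $A^{L_0}$. Every condition has an extension $(L',Q',S')$ satisfying one of the following:
\begin{enumerate}
\item $\int u\,d\nu<0$ for all $\nu\in\mcM(L',A)$;
\item $\int u\,d\nu\ge0$ for some $\nu\in\mcI_e(Q',A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(L,Q,S)$ be the given condition. Apply Lemma~\ref{l:lower} with $E$ trivial to obtain $(L,G,S_1)$ and the groups $P_j$. The compact sets $\mcM(P_j,A)$ decrease to $\mcM(G,A)$. If the closed set $\{\nu:\int u\,d\nu\ge0\}$ is disjoint from $\mcM(G,A)$, then it is disjoint from some $\mcM(P_j,A)$, and the extension $(P_j,Q,S^{P_j})$ satisfies (i).

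Otherwise, there is an ergodic $\nu\in\mcM(G,A)$ with $\int u\,d\nu\ge0$. Let $\psi\colon E\to G$ be given by Theorem~\ref{t:isolate} for the Kazhdan group $G$ and the measure $\nu$. By Lemma~\ref{l:upper}, extend $(L,G,S_1)$ to a condition $(L',G,S_2)$ with $S_2$ Kazhdan. By Lemma~\ref{l:lower}, extend it further to $(L',Q',S')$, so that $E\le Q'$ and $Q'\to G$ extends $\psi$. The kernel of $Q'\to G$ is $S_2^{Q'}$, which is Kazhdan. Hence $\nu\in\mcI_e(Q',A)$, and (ii) holds.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thi:between}]
Denote the given groups by $L_0$ and $Q_0$, and let $S_0=\ker(L_0\to Q_0)$. This is a non-trivial normal subgroup of the non-cyclic group $L_0$, so $(L_0,Q_0,S_0)$ is a condition. We construct conditions $(L_n,Q_n,S_n)$, each extending the previous one. We end every step with an application of Lemma~\ref{l:upper}, so that $S_n$ is Kazhdan for $n\ge1$. In the first step we do nothing else, so $Q_1=Q_0$. In the second, we use Lemma~\ref{l:lower} with $E=\Z$ to make $Q_2$ infinite. In the remaining steps, we meet the following countably many requirements, with the usual bookkeeping.

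\smallskip
(a) \emph{For every $n\ge1$ and $t\in\ker(L_0\to Q_n)$, there is $k\ge n$ with $t^{L_k}\in S_n^{L_k}$.}
Suppose that we are at stage $j\ge n$. Since $\ker(Q_j\to Q_n)=S_n^{Q_j}$, we can write $t^{L_j}=st'$ with $s\in S_n^{L_j}$ and $t'\in\ker(L_j\to Q_j)$. Apply Lemma~\ref{l:upper} to $t'$, and recall that $S_j\le S_n^{L_j}$.

\smallskip
(b) \emph{For every finite index subgroup $N\le L_0$, there is $k\ge1$ with $S_k\le N^{L_k}$.}
At stage $j$, it suffices to replace $S_j$ by $S_j\cap N^{L_j}$.

\smallskip
(c) \emph{For every $A=\{1,\dots,l\}$ and every $u$ in a fixed countable dense set of continuous real functions on $A^{L_0}$, there is $k\ge1$ such that $(L_k,Q_k,S_k)$ satisfies one of the alternatives of Lemma~\ref{l:decide}.}

\smallskip
Let $\Gamma$ be the direct limit of the $L_n$. It is torsion-free and Kazhdan. It maps onto every $Q_n$, so it is infinite. By (a), $\ker(\Gamma\to Q_n)=S_n^\Gamma$ for $n\ge1$, and this group is Kazhdan. In particular, $\ker(\Gamma\to Q_0)$ is Kazhdan. By (b), a finite index subgroup of $\Gamma$ contains $\ker(\Gamma\to Q_k)$ for some $k$. Its image in $Q_k$ contains $\ker(Q_k\to Q_0)$, so it contains $\ker(\Gamma\to Q_0)$.

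By Lemma~\ref{l:permanence}~(i), we have, for all $n\ge1$,
\begin{equation}\label{eq:sandwich}
\mcI_e(Q_n,A)\subseteq\mcI_e(\Gamma,A)\subseteq\mcM(\Gamma,A)\subseteq\mcM(L_n,A).
\end{equation}
Suppose that some $\nu_0\in\mcM(\Gamma,A)$ lies outside the closed convex hull of $\mcI_e(\Gamma,A)$. By the Hahn--Banach theorem, there is $u$ in our countable dense set such that $\int u\,d\nu_0>0$ and $\int u\,d\nu<0$ for all $\nu\in\mcI_e(\Gamma,A)$. In view of \eqref{eq:sandwich}, both alternatives of Lemma~\ref{l:decide} then fail at every stage, which contradicts (c). Therefore the convex hull of $\mcI_e(\Gamma,A)$ is dense for every $A$, and Corollary~\ref{c:hull} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thi:main}]
Apply Theorem~\ref{thi:between} with $L$ a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$ and $Q$ trivial. The resulting group $\Gamma$ is finitely generated and has no proper subgroup of finite index. By Malcev's theorem, it has no non-trivial finite-dimensional representations, so all of its ergodic actions are weakly mixing. The free actions form a $G_\delta$ subset of $\Erg(\Gamma)$. It is dense, by Lemma~\ref{l:transfer} applied to the product of a given ergodic action with a Bernoulli shift. Hence the generic ergodic action is free.
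\end{proof}

\begin{proof}[Proof of Corollary~\ref{ci:quotients}]
Let $Q$ be Kazhdan. By a theorem of Cornulier~\cite{Cor}, every Kazhdan group is a quotient of a torsion-free, hyperbolic, Kazhdan group. (This also follows from \cite[Corollary~1.2]{BO} and Shalom's theorem \cite{Sha} that every Kazhdan group is a quotient of a finitely presented one.) Apply this to $Q\times\Z/2$, which has torsion and is therefore a proper quotient. Theorem~\ref{thi:between} gives a Kazhdan group with a generic action that maps onto $Q$ with finitely generated kernel.

A countable group has only countably many finitely generated subgroups, so it remains to recall that there are continuum many Kazhdan groups. This holds because every finitely generated group embeds in one, for instance by Lemma~\ref{l:lower}.
\end{proof}

\begin{remark*}
Melleray and Tsankov also ask for which subgroups $\Lambda\le\Gamma$ the restriction map $\Hom(\Gamma,\Aut(\mu))\to\Hom(\Lambda,\Aut(\mu))$ is category-preserving, that is, pulls meager sets back to meager sets. For the groups constructed here, this fails for every non-trivial amenable $\Lambda$. Such a subgroup is infinite, and the generic class is mapped into a single conjugacy class, which is meager by \cite{FW}.
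\end{remark*}

Our construction uses property (T) at several points and imposes infinitely many relations. We end with three problems that it leaves open.

\smallskip\noindent\textbf{Questions:}
\begin{enumerate}
\item[(1)] Does every countable group with a generic action have property (T)?
\item[(2)] Is there an infinite, finitely presented group with a generic action?
\item[(3)] Can an infinite simple group have a generic action?
\end{enumerate}

\end{document}
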